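\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ut}{\underline{\theta}}
\newcommand{\ua}{\underline{a}}
\newcommand{\tQ}{\tilde Q}
\newcommand{\hf}{\tfrac12}
\begin{document}

\title{Exact form factors of the scaling $Z(N)$-Ising model:\\
determinants, uniform bounds and convergence of two-point functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A determinant formula is derived for the form factors of the order parameters,
disorder parameters and para-Fermi fields of the scaling $Z(N)$-Ising model.
It holds for every $N$ and for all states, including all bound states. It is
used to show that a $k$-particle form factor is bounded by $C^k$ times a fixed
power of the energy, times pair factors of modulus at most one. As a
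consequence the form factor series of the two-point functions converge at every
nonzero Euclidean distance, grow at most like a power at short distance, and
define tempered distributions on Minkowski space.
\end{abstract}

\section{Introduction}

In the bootstrap approach to an integrable quantum field theory in 1+1
dimensions one starts from the S-matrix, solves for the form factors, and then
sums over intermediate states to obtain Wightman functions. The first two steps
have been carried out for many models. The last one needs estimates of form
factors with arbitrarily many particles, and these are rarely available. We
prove such estimates for the scaling $Z(N)$-Ising model with any $N\geq2$.

The model has particles of types $a=1,\dots,N-1$ with masses
$M_a=M\sin(\pi a/N)$. The particle $a$ is a bound state of $a$ particles of
type 1, and its antiparticle is $N-a$. Two particles of type 1 scatter with the
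amplitude \cite{KS}
\[
S(\theta)=\frac{\sinh\hf(\theta+i\eta)}{\sinh\hf(\theta-i\eta)}\,,\qquad
\eta=\frac{2\pi}{N}\,.
\]
We put $q=e^{i\pi/N}$, $\omega=q^2$ and $\theta_{ij}=\theta_i-\theta_j$. Let
$F_{\ua}(\ut)=\langle0|\mathcal O(0)|\theta_1,\dots,\theta_k\rangle_{a_1\dots a_k}$
be the form factors of a field with statistics factor $\sigma$ and spin $s$. We
write $F_n$ if there are $n$ particles, all of type 1. The form factor
equations \cite{KW,Sm} will be used in the form in which Babujian, Foerster and
Karowski \cite{BFK} impose them for this model:
\begin{enumerate}
\item[(i)] Exchange of neighbours:
$F_n(\dots,\theta_i,\theta_j,\dots)=F_n(\dots,\theta_j,\theta_i,\dots)S(\theta_{ij})$.
\item[(ii)] Crossing:
$\sigma F_n(\theta_1+i\pi,\theta_2,\dots,\theta_n)=F_n(\theta_2,\dots,\theta_n,\theta_1-i\pi)$.
\item[(iii)] Annihilation of $N$ particles: with a constant $\Gamma_N\neq0$
fixed by the S-matrix,
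\[
\operatorname*{Res}_{\theta_{N-1\,N}=i\eta}\cdots\operatorname*{Res}_{\theta_{12}=i\eta}F_n
=\Gamma_N\,F_{n-N}(\theta_{N+1},\dots,\theta_n)
\Big(1-\sigma\prod_{j>N}S(\theta_{Nj})\Big).
\]
\item[(iv)] Bound states: up to a constant factor depending only on $a$, a
particle of type $a$ and rapidity $\theta$ is obtained as the $(a-1)$-fold
residue at the \emph{string} of rapidities
\begin{equation}
\theta+i\pi(a+1-2p)/N\,,\qquad p=1,\dots,a\,.\label{string}
\end{equation}
\item[(v)] Lorentz covariance: $F_n(\ut+\lambda)=e^{s\lambda}F_n(\ut)$.
\end{enumerate}

In \cite{BFK} these equations were solved by multiple contour integrals for
fields $\psi_{Q\tQ}$ with charge $Q$ and dual charge $\tQ$. This family
contains the order parameters $\sigma_Q=\psi_{Q0}$, the disorder parameters
$\mu_{\tQ}=\psi_{0\tQ}$ and the para-Fermi fields $\psi_Q=\psi_{QQ}$. We obtain
three results for all these fields.

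First, the integrals, whose dimension is about $(N-1)n/N$, are evaluated as a
single determinant of size about $n/N$ (Theorems \ref{tdet} and \ref{tid}).
Second, for all particle types and all real rapidities (Theorem \ref{tbound}),
\begin{equation}
|F_{\ua}(\ut)|\leq C^k\,e^{s\bar\theta+N\Delta/4}
\prod_{1\leq i<j\leq k}d_{a_ia_j}(\theta_{ij})\,,\label{bound}
\end{equation}
where $\bar\theta=\sum a_j\theta_j/\sum a_j$, $\Delta=\max_{i,j}|\theta_{ij}|$ and
\begin{equation}
d_{ab}(\theta)=\left|\frac{\sinh\hf\big(\theta+i\pi(a-b)/N\big)}
{\sinh\hf\big(\theta+i\pi(a+b)/N\big)}\right|<1\,.\label{d}
\end{equation}
Third, the series for the two-point functions converge at every Euclidean
distance $r>0$, with $k$-th term $O(e^{-ck^2/\ln k})$. Their sums are bounded
by a power of $1/r$ as $r\to0$, so the two-point Wightman functions exist as
tempered distributions (Theorem \ref{tconv}).

For $N=2$ the form factors are elementary \cite{BKW}. For $N=3$, the scaling
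three-state Potts model, the first form factors were found in \cite{K}, and
determinant formulae were proposed by Kirillov and Smirnov \cite{KiSm} (see the
account in \cite{BFK}). Determinants of elementary symmetric polynomials are
also familiar from the Lee--Yang and sinh-Gordon models \cite{Z,KM}. For general
$N$, free field representations for states of particles $1$ and $N-1$ were given
in \cite{JKOPS,FPP,FP}. In \cite{FPP,FP} the truncated series were compared
with conformal perturbation theory. Weakly wedge-local fields for the model
were constructed in \cite{CT}.

The closest result on convergence is due to Kozlowski \cite{Ko}. It concerns
space-like two-point functions of the sinh-Gordon model, which has one particle
and no bound states. There the $k$-th term is bounded by $e^{-ck^2/\ln^3k}$, and
the estimate is not uniform as $r\to0$. The same paper reports an unpublished
proof by Smirnov for one correlation function of the Lee--Yang model. We know of
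no earlier proof of convergence for the $Z(N)$-model with $N\geq3$. We do not
treat the higher currents of \cite{BFK}, nor functions of three or more points.
For the latter, convergence is an assumption also in the sinh-Gordon analysis of
\cite{KoSi}.

Section \ref{s2} illustrates the problem for $N=2,3$. Section \ref{s3} contains
the determinant formula and examples. The bound (\ref{bound}) is derived in
Section \ref{s4} and applied in Section \ref{s5}. Integral formulae and two
longer proofs are in the appendices. The letters $C,c$ denote positive constants
which may change from line to line. Unless stated otherwise they depend only
on $N$.

\section{Z(2)- and Z(3)-form factors}\label{s2}

For $N=2$ the order parameter has the form factors \cite{BKW}
\[
F_n(\ut)=(2i)^{(n-1)/2}\prod_{i<j}\tanh\hf\theta_{ij}\qquad(n\text{ odd}).
\]
Here $d_{11}(\theta)=|\tanh\hf\theta|$, so (\ref{bound}) is evident. The
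$n$-particle contribution to the two-point function at distance $r$ is at most
$(CK_0(Mr))^n/n!$, with $K_0$ the modified Bessel function. This gives both
convergence and a power bound at short distance.

For $N=3$ a form factor is no longer a product over pairs. There is an extra
factor built from the elementary symmetric polynomials $e_r$ of the variables
$x_j=e^{\theta_j}$. For $\sigma_1$ and four particles it is \cite{K,BFK}
\begin{equation}
\sum_ie^{\theta_i}\sum_je^{-\theta_j}-1
=e_4^{-2}\det\begin{pmatrix}e_1&-e_4\\-e_4&e_3e_4\end{pmatrix}.\label{ex3}
\end{equation}
For $n$ particles the polynomial has degree of order $n^2$, and the number of
pair factors is of the same order. A loss of $e^{cn^2}$ in estimating either
would overwhelm the $1/n!$ of the series. We therefore need a formula in which
the two can be compared exactly at order $n^2$. The right hand side of
(\ref{ex3}) is a first instance of it.

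\section{Z(N)-form factors}\label{s3}

\subsection{The general determinant formula}

As pair factor we take
\begin{equation}
\zeta(\theta)=\frac{\sinh\hf\theta}{\sinh\hf(\theta-i\eta)}\,h(\theta)\,,\qquad
\ln h(\theta)=\int_0^\infty dt\left(\frac{\sinh(2t/N)}{t\sinh^2t}
\cos\frac{t\theta}{\pi}-\frac{2}{Nt^2}\right).\label{zeta}
\end{equation}
The integral converges for $|\operatorname{Im}\theta|<2\pi-\eta$. By
\cite[Appendix A]{BFK}, $\zeta$ is a constant multiple of
\[
\frac{F^{\min}(\theta)}{\sinh\hf(\theta+i\eta)\sinh\hf(\theta-i\eta)}\,,
\]
where $F^{\min}$ is the minimal form factor of two particles of type 1. Thus
$\zeta$ is meromorphic and
\begin{equation}
\zeta(\theta)=\zeta(-\theta)S(\theta)\,,\qquad
\zeta(\theta+2\pi i)=\zeta(-\theta)\,.\label{watson}
\end{equation}
In the strip $0<\operatorname{Im}\theta<2\pi$ it has no zeros, and its only poles
are simple poles at $i\eta$ and $2\pi i-i\eta$. They merge into a double pole for
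$N=2$. In Appendix \ref{aA} we check that
\begin{equation}
\prod_{p=0}^{N-1}\zeta(\theta+ip\eta)
=\frac1{4\sinh\hf\theta\,\sinh\hf(\theta-i\eta)}\,.\label{prod}
\end{equation}

Let $E(z)=\prod_{j=1}^n(1+x_jz)=\sum_re_rz^r$. The B\'ezout matrix of the two
polynomials $E(qz)$ and $E(z/q)$ is defined by
\begin{equation}
B(z,z')=\frac{E(qz)E(z'/q)-E(z/q)E(qz')}{2i(z-z')}
=\sum_{r,r'=0}^{n-1}B_{rr'}z^rz'^{\,r'}\,.\label{bez}
\end{equation}
It is symmetric, and expansion in $z'/z$ gives
\begin{equation}
B_{rr'}=\sum_{j\geq0}\sin\frac{\pi(r-r'+1+2j)}{N}\;e_{r+1+j}\,e_{r'-j}\,.\label{Brr}
\end{equation}
The form factors are obtained by keeping every $N$-th row and every $N$-th
column.

We call integers $0\leq Q,\alpha,\gamma\leq N-1$ \emph{admissible} if
\[
\alpha,\gamma<Q\,,\qquad\text{or}\qquad\alpha,\gamma\geq Q\,,\qquad\text{or}\qquad
(\alpha,\gamma)=(Q,Q-1)\,.
\]
For $n=Nl+Q$ with $l\geq0$ put $L=l+1$ in the first case and $L=l$ in the other
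two. Define
\begin{gather}
D_n=\det\big(B_{\alpha+Ni,\,\gamma+Nj}\big)_{0\leq i,j<L}\,,\qquad
\delta=\alpha+\gamma+1\,,\qquad\nu=2L-1+\frac{\delta-n}{N}\,,\nonumber\\
F_n(\ut)=N_n\,e^{-\nu\sum\theta_j}\,D_n(x_1,\dots,x_n)
\prod_{i<j}\zeta(\theta_{ij})\,.\label{F}
\end{gather}
An empty determinant is 1, and $F_n=0$ if $n\not\equiv Q\bmod N$.

The main property of $D_n$ is its behaviour near a \emph{wheel}, that is, near
$\epsilon=0$ in
\begin{equation}
x_p=\omega^{N-p}y\quad(p=1,\dots,N-1)\,,\qquad x_N=y(1+\epsilon)\,.\label{wheel}
\end{equation}

\begin{lemma}\label{lrec}
Let $n\geq N$, $z_0=-1/y$ and $\hat E(z)=\prod_{j>N}(1+x_jz)$. At the point
(\ref{wheel})
\begin{equation}
D_n=c_0\,\epsilon\,y^{\delta+2N(L-1)}\hat E(z_0)
\big[\hat E(\omega z_0)-\omega^\delta\hat E(z_0/\omega)\big]
D_{n-N}(x_{N+1},\dots,x_n)+O(\epsilon^2)\label{rec}
\end{equation}
with $c_0=(-q)^{-\delta}/(2i)$.
\end{lemma}

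\begin{proof}
Consider the polynomial
\begin{equation}
b(u,u')=\sum_{i,j\geq0}B_{\alpha+Ni,\gamma+Nj}u^iu'^{\,j}
=\frac1{N^2}\sum_{z^N=u}\ \sum_{z'^N=u'}z^{-\alpha}z'^{\,-\gamma}B(z,z')\,.\label{b}
\end{equation}
It has degree less than $L$ in each variable, so $D_n$ is the determinant of its
coefficient matrix. In the first two admissible cases this holds because
$\alpha+NL$ and $\gamma+NL$ are at least $n$. In the third case the column
$\gamma+NL=n-1$ also occurs in (\ref{b}). Its entries are
\begin{equation}
B_{r,n-1}=\sin\frac{\pi(n-r)}N\,e_ne_r\,,\label{last}
\end{equation}
and they vanish for $r\equiv Q\bmod N$.

Put $u_1=-z_0^N$. At $\epsilon=0$ we have
$E(q^{\pm1}z)=(1-z^N/u_1)\hat E(q^{\pm1}z)$. Hence
\[
b(u,u')=(1-u/u_1)(1-u'/u_1)\,\hat b(u,u')+O(\epsilon)\,,
\]
where $\hat b$ is built from $\hat E$. In each variable use the basis consisting
of $1$ and $(1-u/u_1)u^i$, $0\leq i\leq L-2$. The coefficient matrix then has
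corner entry $b(u_1,u_1)$, and its first row and column are $O(\epsilon)$. The
remaining block is the matrix of $\hat b$ up to $O(\epsilon)$. Therefore
\begin{equation}
D_n=u_1^{-2(L-1)}\,b(u_1,u_1)\,D_{n-N}+O(\epsilon^2)\,.\label{corner}
\end{equation}

At the points $z=\omega^pz_0$ one has $zE'(z)=-N\hat E(z)+O(\epsilon)$. The
polynomial $E$ vanishes at all of them except $z_0$, where
$E(z_0)=-N\epsilon\hat E(z_0)$. In the sum (\ref{b}) for $b(u_1,u_1)$ the terms
with $z\neq z'$ are thus $O(\epsilon^2)$. On the diagonal
\[
2iz\,B(z,z)=qzE'(qz)E(z/q)-(z/q)E'(z/q)E(qz)\,,
\]
and only $z=qz_0$ and $z=z_0/q$ contribute. We find
\[
b(u_1,u_1)=\frac{\epsilon}{2i}\hat E(z_0)
\big[(qz_0)^{-\delta}\hat E(\omega z_0)-(z_0/q)^{-\delta}\hat E(z_0/\omega)\big]
+O(\epsilon^2)\,.
\]
Together with (\ref{corner}) this is (\ref{rec}).
\end{proof}

\begin{theorem}\label{tdet}
For admissible $Q,\alpha,\gamma$ there are constants $N_n\neq0$, with $N_Q=1$ and
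$|N_n|\leq C^l$, such that the functions (\ref{F}) satisfy {\rm(i)--(iii)} and
{\rm(v)} with
\begin{equation}
\sigma=\omega^{\delta-Q}\,,\qquad s=(L-n/N)(\delta-N+NL-n)\,.\label{spin}
\end{equation}
The form factors of arbitrary particles, defined by {\rm(iv)}, are
\begin{equation}
F_{\ua}(\ut)=N_n\,e^{-\nu\sum a_j\theta_j}\,D_n\prod_{j=1}^kc_{a_j}
\prod_{i<j}\zeta_{a_ia_j}(\theta_{ij})\,,\qquad n=\sum_ja_j\,.\label{Fa}
\end{equation}
Here the $c_a$ are constants, $D_n$ is computed from
\begin{equation}
E(z)=\prod_{j=1}^k\prod_{p=1}^{a_j}\big(1+e^{\theta_j}q^{a_j+1-2p}z\big)\,,\label{Ea}
\end{equation}
and $\zeta_{ab}(\theta)=\prod_{p=1}^a\prod_{p'=1}^b
\zeta\big(\theta+i\pi(a-b-2p+2p')/N\big)$.
\end{theorem}

\begin{proof}
The polynomial $D_n$ is symmetric and $e^{2\pi i\nu}=\sigma$, so (i) and (ii)
follow from (\ref{watson}). By (\ref{Brr}), $D_n$ is homogeneous of degree
$L\delta+NL(L-1)$. Subtracting $n\nu$ gives (v) with the spin (\ref{spin}), which
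does not depend on $l$.

For (iii) take the first $N-2$ residues, which leads to (\ref{wheel}). The factors
$\zeta(\theta_{ij})$ with $i<j\leq N$ then have a double pole in $\epsilon$, whose
leading coefficient is a nonzero constant. By Lemma \ref{lrec} a simple pole
remains. Put $n'=n-N$. At $\epsilon=0$ equation (\ref{prod}) and the definition of
$S$ give
\[
\prod_{p\leq N<j}\zeta(\theta_{pj})
=\frac{(q/y)^{n'}\prod_{j>N}x_j}{\hat E(z_0)\hat E(\omega z_0)}\,,\qquad
\prod_{j>N}S(\theta_{Nj})=\omega^Q\,\frac{\hat E(z_0/\omega)}{\hat E(\omega z_0)}\,.
\]
Multiplying (\ref{rec}) by the first expression produces the factor
$1-\sigma\prod S$. The total power of $y$ is $\delta+2N(L-1)-n'-N\nu=0$. The factor
$\prod_{j>N}x_j$ changes $\nu$ into $\nu-1$, which is its value for $n'$ particles.
Hence (iii) holds if $N_n/N_{n-N}$ is a suitable phase times a positive number
depending only on $N$.

A string has at most $N-1$ members. Within it, only the factors $\zeta$ of
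neighbours are singular. For distinct real $\theta_j$ the residues in (iv)
therefore give constants $c_{a_j}$, and all other factors of (\ref{F}) are simply
evaluated on the strings. This is (\ref{Fa}).
\end{proof}

\subsection{Examples of fields and determinants}

\begin{theorem}\label{tid}
Let $0\leq Q,\tQ\leq N-1$, not both zero. Up to normalization, the form factors
of $\psi_{Q\tQ}$ constructed in {\rm\cite{BFK}} are given by (\ref{F}) with
\[
\alpha=\min(Q,\tQ)\,,\qquad\gamma=\max(Q,\tQ)-1\,.
\]
\end{theorem}

The proof is in Appendix \ref{aB}. For these values (\ref{spin}) becomes
$\sigma=\omega^{\tQ}$ and $s=\min(Q,\tQ)-Q\tQ/N$, as in \cite{BFK}.

\medskip\noindent\textbf{The disorder parameters:} For $\mu_{\tQ}$ and $n=N$ we have
$L=1$ and $D_N=\sin(\pi\tQ/N)\,e_{\tQ}$. Thus
\[
F_N\propto e_{\tQ}\,e^{-(\tQ/N)\sum\theta_j}\prod_{i<j}\zeta(\theta_{ij})\,.
\]

\noindent\textbf{The order parameter $\sigma_1$:} For $n=N+1$ we have $L=\nu=2$ and
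\[
D_{N+1}=\sin^2(\pi/N)\,e_{N+1}(e_1e_N-e_{N+1})\,.
\]
The left hand side of (\ref{ex3}) is therefore the correct factor for every $N$.

\medskip\noindent\textbf{Other solutions:} Theorem \ref{tdet} contains more than the
fields $\psi_{Q\tQ}$. For $N\geq3$ and $(Q,\alpha,\gamma)=(0,1,N-2)$ one finds
$\sigma=1$, $s=0$ and
\begin{equation}
F_N\propto\sum_ie^{\theta_i}\sum_je^{-\theta_j}\prod_{i<j}\zeta(\theta_{ij})\,.\label{trace}
\end{equation}
For $N=3$ this is the three-particle form factor of the trace of the energy
momentum tensor in \cite{BFK}. All results below hold for every admissible triple.

\section{Bounds on form factors}\label{s4}

\subsection{The general bound}

\begin{theorem}\label{tbound}
There is a constant $C$, depending only on $N$, such that the form factors
(\ref{Fa}) satisfy (\ref{bound}) for all $k\geq1$, all types $a_1,\dots,a_k$ and
all real $\theta_1,\dots,\theta_k$.
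\end{theorem}

The coefficient of $\Delta$ in (\ref{bound}) is independent of $k$. It cannot be
replaced by zero for all admissible triples, since (\ref{trace}) grows like
$e^{\theta_1/N}$ for $\theta_1\to\infty$.

We shall express both the pair factors and the determinant through the energy of
one charge density on the real line. Define
\begin{gather}
f_a(w)=\frac1{2\pi}\,\frac{\sin(\pi a/N)}{\cosh w+\cos(\pi a/N)}\,,\qquad
\varrho(w)=\sum_{j=1}^kf_{a_j}(w-\theta_j)\,,\label{rho}\\
V(w)=\ln\Big|2\sinh\frac{Nw}2\Big|\,,\qquad
\langle f,g\rangle=\iint V(w-w')f(w)g(w')\,dw\,dw'\,.\nonumber
\end{gather}
The total mass of $\varrho$ is $n/N$. Two exact identities are derived in Appendix
\ref{aA}. The first is
\begin{equation}
\prod_{i<j}|\zeta_{a_ia_j}(\theta_{ij})|
=e^{-\langle\varrho,\varrho\rangle}\prod_je^{\langle f_{a_j},f_{a_j}\rangle}
\prod_{i<j}d_{a_ia_j}(\theta_{ij})\,.\label{pair}
\end{equation}
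The second holds for the polynomial (\ref{Ea}) when $\bar\theta=0$:
\begin{equation}
\ln|E(qe^{-w})|=(V*\varrho)(w)-nw/2\,.\label{pot}
\end{equation}
It remains to show that $|D_n|$ is not much larger than
$e^{\langle\varrho,\varrho\rangle}$.

\subsection{Estimate of the determinant}

For a positive continuous function $W$ on $(0,\infty)$ introduce the Gram
determinant
\[
G_\alpha=\det\left(\int_0^\infty\frac{\xi^{2\alpha+N(i+j)}}{W(\xi)^2}\,d\xi
\right)_{0\leq i,j<L}
\]
and likewise $G_\gamma$. We assume that the integrals converge.

\begin{lemma}\label{lop}
Let $x_1,\dots,x_n$ be complex, and suppose that $|E(q^j\xi)|\leq A\,W(\xi)$ for
all odd $j$ and all $\xi>0$. Then
\[
|D_n|\leq(2\pi A^2)^L\,(G_\alpha G_\gamma)^{-1/2}\,.
\]
\end{lemma}

\begin{proof}
Let $T$ be the operator on $L^2((0,\infty),d\xi)$ with kernel
\[
T(\xi,\xi')=\frac{\xi^\alpha\xi'^{\,\gamma}\,b(\xi^N,\xi'^{\,N})}{W(\xi)W(\xi')}
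=\frac1{N^2}\sum_{p,p'=0}^{N-1}\omega^{-p\alpha-p'\gamma}\,
\frac{B(\omega^p\xi,\omega^{p'}\xi')}{W(\xi)W(\xi')}\,.
\]
It maps the span of the functions $\xi^{\gamma+Nj}/W$ to the span of the functions
$\xi^{\alpha+Ni}/W$, where $0\leq i,j<L$. In orthonormal bases of these spaces its
determinant has modulus $|D_n|(G_\alpha G_\gamma)^{1/2}$. This number is at most
$\|T\|^L$.

By (\ref{bez}), $T$ is $1/(2N^2)$ times a sum of $2N^2$ operators of the form
$UHU'$. Here $U,U'$ are multiplications by functions of modulus at most $A$, and $H$
has kernel $1/(\xi+e^{i\varphi}\xi')$ with $|\varphi|\leq\pi$. For $p=p'$, that is
$|\varphi|=\pi$, both terms of (\ref{bez}) are taken as principal values. The Mellin
transform turns $H$ into multiplication by
\[
\int_0^\infty\frac{x^{-1/2+i\tau}\,dx}{1+e^{i\varphi}x}\,,\qquad\tau\in\mathbb R\,.
\]
The modulus of this integral is $\pi e^{\varphi\tau}/\cosh\pi\tau$ for
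$|\varphi|<\pi$, and $\pi|\tanh\pi\tau|$ for the principal value. Hence
$\|H\|\leq2\pi$ and $\|T\|\leq2\pi A^2$.
\end{proof}

The next lemma is the reason why all bound states can be treated at once.

\begin{lemma}\label{lmono}
For the polynomial (\ref{Ea}) with real $\theta_j$, the function
$W(\xi)=|E(q\xi)|$ satisfies the assumptions of Lemma \ref{lop} with $A=1$.
\end{lemma}

\begin{proof}
The factors of $E(q\xi)$ are $1+e^{\theta_j}q^{a_j+2-2p}\xi$ with
$|a_j+2-2p|<N$, so $W>0$. The Gram integrals converge because $W$ grows like
$\xi^n$, while $\alpha+N(L-1)$ and $\gamma+N(L-1)$ are at most $n-1$.

The product over each string telescopes:
\[
\frac{E(qz)}{E(z/q)}=\prod_{j=1}^k
\frac{1+e^{\theta_j}q^{a_j}z}{1+e^{\theta_j}q^{-a_j}z}\,.
\]
For $\arg z=\varphi\in[0,\pi]$ each factor has modulus at most 1, since
$\cos(\varphi+\pi a/N)\leq\cos(\varphi-\pi a/N)$. Taking $z=q^2\xi,q^4\xi,\dots$
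gives $|E(q\xi)|\geq|E(q^3\xi)|\geq\cdots$ for the odd exponents up to $N$. Negative
exponents follow by complex conjugation, because $E$ has real coefficients.
\end{proof}

\begin{lemma}\label{lgram}
For $W$ as in Lemma \ref{lmono} and $\bar\theta=0$,
\[
\ln G_\alpha\geq-\langle\varrho,\varrho\rangle-N\Delta/4-Ck\,,
\]
and the same holds for $G_\gamma$.
\end{lemma}

By (\ref{pot}), $G_\alpha$ is the partition function of a logarithmic gas in the
neutralizing background $\varrho$. The lower bound is proved in Appendix \ref{aC}.

\begin{proof}[Proof of Theorem \ref{tbound}]
By (v) we may assume $\bar\theta=0$, so that the exponential in (\ref{Fa}) is 1.
Since $n\leq(N-1)k$, we have $l\leq L\leq k$. Lemmas \ref{lop}--\ref{lgram} give
\[
|D_n|\leq C^k\,e^{\langle\varrho,\varrho\rangle+N\Delta/4}\,.
\]
On multiplying by (\ref{pair}) the energy $\langle\varrho,\varrho\rangle$ cancels.
The remaining constants are bounded by $C^k$.
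\end{proof}

\section{Sums over intermediate states}\label{s5}

\subsection{The two-point Wightman functions}

Let $\mathcal O,\mathcal O'$ be fields with form factors $F,F'$ from Theorem
\ref{tdet}. Their two-point function is defined by the series
\begin{equation}
\langle0|\mathcal O(x)\mathcal O'^{\dagger}(0)|0\rangle
=\sum_{k\geq0}\frac1{k!}\sum_{\ua}\int\frac{d^k\theta}{(4\pi)^k}\,
F_{\ua}(\ut)\overline{F'_{\ua}(\ut)}\,e^{-iPx}\,,\label{W}
\end{equation}
where $P=\sum_jM_{a_j}(\cosh\theta_j,\sinh\theta_j)$. At Euclidean distance $r$,
that is for $x=(-ir,0)$, the $k$-th term is majorized by
\[
w_k(r)=\frac1{k!}\sum_{\ua}\int\frac{d^k\theta}{(4\pi)^k}\,
|F_{\ua}(\ut)F'_{\ua}(\ut)|\,e^{-rP^0}\,.
\]

\begin{theorem}\label{tconv}
There are constants $C,c,p>0$, depending only on $N$, with the following
properties.
\begin{enumerate}
\item[(a)] The sum $\sum_kw_k(r)$ is finite for every $r>0$. It is at most
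$C(M_1r)^{-p}$ for $M_1r\leq1$.
\item[(b)] For every $r>0$ and all $k\geq k_0(r)$ one has
$w_k(r)\leq\exp(-ck^2/\ln k)$.
\item[(c)] The series (\ref{W}) converges absolutely and locally uniformly when
$-\operatorname{Im}x$ lies in the open forward light cone. For real $x$ it
converges in the space $\mathcal S'(\mathbb R^2)$ of tempered distributions.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $t=M_1r$, $R=\max_j|\theta_j|$, $U=\sum_j\cosh\theta_j$ and
$p_0=|s|+|s'|+N$. Theorem \ref{tbound} gives
$|F_{\ua}F'_{\ua}|\leq C^ke^{p_0R}\prod d^2_{a_ia_j}$. Moreover $e^R\leq2U$,
$rP^0\geq tU$ and $U^{p_0}e^{-tU/2}\leq Ct^{-p_0}$. For $k\geq1$ it follows that
\begin{equation}
w_k(r)\leq t^{-p_0}\,\frac{C^k}{k!}\sum_{\ua}\int d^k\theta\;e^{-tU/2}
\prod_{i<j}d_{a_ia_j}(\theta_{ij})^2\,.\label{wk}
\end{equation}

(a) Using $d_{ab}\leq1$ we get
$\sum_{k\geq1}w_k\leq t^{-p_0}\exp\big(CK_0(t/2)\big)$. For $t\leq1$ one has
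$K_0(t/2)\leq\ln(1/t)+C$, which gives the power bound.

(b) If at least $k/2$ rapidities satisfy $|\theta_j|>\ln k$, then
$e^{-tU/4}\leq e^{-tk^2/16}$. Otherwise at least $k/2$ rapidities lie in
$[-\ln k,\ln k]$. Sort these particles by type and by unit intervals of rapidity,
into at most $(N-1)(2\ln k+1)$ classes. By the Cauchy--Schwarz inequality, for large
$k$ at least $ck^2/\ln k$ pairs lie in a common class. Each such pair has
$d_{aa}(\theta_{ij})\leq d_{aa}(1)<1$. In both cases
$e^{-tU/4}\prod d^2\leq\exp(-ck^2/\ln k)$ for $k\geq k_0(r)$. The rest of (\ref{wk})
is at most $t^{-p_0}(CK_0(t/4))^k/k!$, which tends to zero.

(c) For $v=-\operatorname{Im}x$ we have $|e^{-iPx}|\leq e^{-(v^0-|v^1|)P^0}$, so the
first claim follows from (a). For real $x$ the $k$-th term is the Fourier transform
of a complex measure $\rho_k$ in the variable $P$. For $\Lambda\geq M_1$,
\[
\sum_k|\rho_k|\big(\{P^0\leq\Lambda\}\big)\leq e\sum_kw_k(1/\Lambda)
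\leq C(\Lambda/M_1)^p\,.
\]
The measures are supported in $|P^1|\leq P^0$. By dominated convergence
$\sum_k\rho_k$ converges in $\mathcal S'$, and so does its Fourier transform.
\end{proof}

\subsection{External particles}

The matrix elements of a product of two fields, as they occur in the derivation of
commutation rules in \cite[Section 5]{BFK}, involve form factors with a fixed number
of further particles at complex rapidities. The bound extends to this case away from
the lines on which poles may lie.

\begin{lemma}\label{lext}
Let $(\beta_1,\dots,\beta_m)$ range over a compact set on which
$\operatorname{Im}\beta_i\notin(\pi/N)\mathbb Z$ and
$\beta_i-\beta_j\notin i\eta\mathbb Z$ for $i\neq j$. Then for $k\geq1$ and real
$\theta_j$
\[
|F_{1\dots1\,\ua}(\underline\beta,\ut)|\leq C^ke^{(|s|+N/2)\max_j|\theta_j|}
\prod_{i<j}d_{a_ia_j}(\theta_{ij})\,,
\]
where $C$ now depends also on the compact set. The same holds for any order of the
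arguments.
\end{lemma}

\begin{proof}
Compare with the real configuration $(\operatorname{Re}\underline\beta,\ut)$, and
take $W$ and $\varrho$ from that configuration. Since
\[
|1+e^{\beta}q^j\xi|\leq1+e^{\operatorname{Re}\beta}\xi
\leq\sqrt2\,|1+e^{\operatorname{Re}\beta}q\xi|\,,
\]
Lemma \ref{lop} applies with $A=2^{m/2}$. Lemma \ref{lgram} and the modulus of the
exponential in (\ref{Fa}) are unchanged.

The poles of $\zeta$ lie in $i\eta\mathbb Z$. By (\ref{watson}) and (\ref{asym})
below, $|\zeta_{1a}(\pm(\beta_i-\theta))|\leq
Ce^{-a|\operatorname{Re}\beta_i-\theta|/N}$. Again by (\ref{asym}), this is at most
$C\,h_{1a}(\operatorname{Re}\beta_i-\theta)$, with $h_{1a}$ as in (\ref{hab}). So the
product of all pair factors is at most
$C^ke^{-\langle\varrho,\varrho\rangle}\prod_{i<j}d_{a_ia_j}(\theta_{ij})$. We conclude
as for Theorem \ref{tbound}.
\end{proof}

The proof of Theorem \ref{tconv} uses only a bound of this form. Its conclusions
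therefore also hold, with constants depending on the compact set, when $F$ and $F'$
contain such external particles. We make no claim about the limit in which the
external rapidities approach the excluded lines.

\appendix

\section{Some integral formulae}\label{aA}

For an odd function $f$ with $f(t)=f_0/t+O(t)$ at $t=0$ write
\[
[f](w)=\int_0^\infty dt\left(\frac{f(t)}t\cos\frac{tw}\pi-\frac{f_0}{t^2}\right).
\]
This is linear in $f$, and $\ln h=[\sinh(2t/N)/\sinh^2t]$. If $f$ decays
exponentially, the Riemann--Lebesgue lemma gives $[f](w)=-f_0|w|/2+o(1)$ for real
$w\to\pm\infty$. In particular
\begin{equation}
|h(\theta)|\,e^{|\operatorname{Re}\theta|/N}\to1\qquad
(\operatorname{Re}\theta\to\pm\infty)\,,\label{asym}
\end{equation}
uniformly in closed substrips of $|\operatorname{Im}\theta|<2\pi-\eta$. We use the
standard Fourier integrals
\begin{equation}
\int f_a(w)\cos\frac{tw}\pi\,dw=\frac{\sinh(at/N)}{\sinh t}\,,\qquad
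\ln|2\cosh\hf(w+i\pi y)|=-\Big[\frac{\cosh yt}{\sinh t}\Big](w)\,.\label{four}
\end{equation}
The second holds for $|y|\leq1$, with $w\neq0$ if $|y|=1$. Rescaling the case $y=1$
gives $V=-[\coth(t/N)]$. Convolution of $[f]$ with $f_a$ multiplies $f$ by
$\sinh(at/N)/\sinh t$. Summation of $[f]$ over a string (\ref{string}) multiplies $f$
by $\sinh(at/N)/\sinh(t/N)$.

\medskip\noindent\textbf{Proof of (\ref{prod}):} The sum of $\ln h$ over a string of
length $N$ centred at $\theta$ is
\[
\Big[\frac{2\cosh(t/N)}{\sinh t}\Big](\theta)
=-\ln\big(4\cosh\hf(\theta+i\pi/N)\cosh\hf(\theta-i\pi/N)\big)\,.
\]
Shifting $\theta$ by $i\pi(N-1)/N$ gives
$\prod_{p=0}^{N-1}h(\theta+ip\eta)=-1/\big(4\sinh\hf\theta\sinh\hf(\theta-i\eta)\big)$.
The hyperbolic prefactors in (\ref{zeta}) telescope to $-1$.

\medskip\noindent\textbf{Proof of (\ref{pair}):} Let $h_{ab}$ be the product of the
factors $h$ in $\zeta_{ab}$. For real $\theta$ all its arguments lie in the strip of
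convergence, and
\begin{equation}
\ln h_{ab}=\Big[2\coth\frac tN\,\frac{\sinh(at/N)\sinh(bt/N)}{\sinh^2t}\Big]
=-2\,V*f_a*f_b\,.\label{hab}
\end{equation}
Put $s_j=\sinh\hf(\theta+i\pi j/N)$. The hyperbolic factors of $\zeta_{ab}$ telescope
to $\prod_{j=0}^{b-1}s_{a-b+2j}/s_{-a-b+2j}$. Since $|s_{-j}|=|s_j|$, the modulus of
this product is $|s_{a-b}/s_{a+b}|=d_{ab}$. Thus $|\zeta_{ab}|=d_{ab}h_{ab}$; in
particular $\zeta_{ab}$ is regular on the real axis. Finally (\ref{hab}) gives
$\sum_{i,j}\ln h_{a_ia_j}(\theta_{ij})=-2\langle\varrho,\varrho\rangle$. Removing the
terms $i=j$ yields (\ref{pair}).

\medskip\noindent\textbf{Proof of (\ref{pot}):} A particle of type $a$ and rapidity
$\theta$ contributes to $\ln|E(qe^{-w})|$ the amount
\[
\frac a2(\theta-w)+\sum_{p=1}^a\ln\big|2\cosh\hf\big(\theta-w+i\pi(a+2-2p)/N\big)\big|\,.
\]
We have $\sum_p\cosh\big((a+2-2p)t/N\big)=\coth(t/N)\sinh(at/N)$. By (\ref{four}) the
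sum of logarithms equals $(V*f_a)(w-\theta)$. Summing over the particles gives
(\ref{pot}).

\section{Proof of Theorem \ref{tid}}\label{aB}

\noindent\textbf{The integrals as finite sums:} Let
$\phi(z)=1/\big(\sinh\hf z\,\sinh\hf(z+i\eta)\big)$. For $c=0,\dots,N-1$ put
$m_c=l+1$ if $1\leq c\leq Q$ and $m_c=l$ otherwise. Put $\chi_c=1$ if
$1\leq c\leq\tQ$ and $\chi_c=0$ otherwise. In \cite[Section 4]{BFK} the form factor of
$\psi_{Q\tQ}$ is a constant times $\prod_{i<j}F^{\min}(\theta_{ij})$ times an integral
over variables $z_{cj}$, with $1\leq c\leq N-1$ and $1\leq j\leq m_c$. The contours are
small circles around the $\theta_i$. The integrand is\footnote{For two variables with
the same $c$ we use the factor $\tau(z)=1/(\phi(z)\phi(-z))$. This is the relation
stated in \cite{BFK} for $N=2,3$. It has the zeros at $0,\pm i\eta$ that are used in the
proof for general $N$ given there.}
\[
\frac{\prod_{c,j}\prod_i\phi(z_{cj}-\theta_i)}
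{\prod_c\prod_{j\neq j'}\phi(z_{cj}-z_{cj'})\prod_{c<c'}\prod_{j,j'}\phi(z_{cj}-z_{c'j'})}
\,\exp\Big(\sum_{c,j}\chi_cz_{cj}-\frac{\tQ}N\sum_i\theta_i\Big)\,.
\]
A residue is nonzero only if the $z_{cj}$ sit at distinct $\theta_i$. Give the index
$i$ the colour $c_i=c$ if $\theta_i$ is occupied by some $z_{cj}$, and the colour
$c_i=0$ if it is not occupied. The residue is a fixed constant times
$\prod_{c_i>c_j}\phi(\theta_{ij})$ times the exponential. Consequently the form factor
has the shape (\ref{F}), with $D_n$ replaced by
\begin{equation}
P_n=\sum_{\text{colourings}}\ \prod_ix_i^{p_{c_i}}
\prod_{i\neq j,\ c_i=c_j}(x_i-\omega x_j)
\prod_{c_i>c_j}\frac{x_i-\omega x_j}{x_i-x_j}\,,\qquad p_c=2L-l-m_c+\chi_c\,.\label{P}
\end{equation}
Each colour $c$ is used $m_c$ times. The exponents $p_c$ are nonnegative and independent
of $l$. The function $P_n$ is symmetric and has at most simple poles at $x_i=x_j$, so it
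is a polynomial. We must show that it is a nonzero multiple of $D_n$.

\medskip\noindent\textbf{Recursion:} At the point (\ref{wheel}) a term of (\ref{P})
vanishes unless $c_1<\dots<c_{N-1}$. It contains the factor $x_N-\omega x_1=y\epsilon$ if
$c_N\geq c_1$, and the factor $x_{N-1}-\omega x_N=-\omega y\epsilon$ if
$c_N\leq c_{N-1}$. It is therefore $O(\epsilon^2)$ unless $(c_1,\dots,c_N)$ is
$(0,1,\dots,N-1)$ or $(1,\dots,N-1,0)$.

In the first case the factors linking the wheel to another variable $x$ of colour $c$
telescope to $-\omega^{-c}(x-y)(x-y/\omega)$. To first order in $\epsilon$ these terms
add up to a nonzero constant times
\[
\epsilon\,y^{2(n-N)+\sum_cp_c}\,\hat E(z_0)\hat E(\omega z_0)\,P_{n-N}\,.
\]
The exponent of $y$ equals $\delta+2N(L-1)$, since $\delta=Q+\tQ$. The second case
follows from the first by $y\to\omega y$ and $\epsilon\to-\epsilon$. Hence $P_n$ obeys
(\ref{rec}), with another nonzero constant in place of $c_0$.

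\medskip\noindent\textbf{Behaviour at zero:} If $\tQ<Q$, all $p_c$ are at least 1, and
the last column of $D_n$ is given by (\ref{last}). In this case we divide $P_n$ and $D_n$
by $e_n$ and lower all $p_c$ by 1, keeping the notation. Then in every case
$p_c\in\{0,1\}$. The number of colours with $p_c=0$ is
\[
\kappa=N-(\tQ-Q)\quad\text{if }\tQ\geq Q\,,\qquad\kappa=Q-\tQ\quad\text{if }\tQ<Q\,.
\]
Both polynomials vanish when $\kappa+1$ variables are zero. Equivalently, each of their
monomials omits at most $\kappa$ variables. For $P_n$, scale $\kappa+1$ variables to zero
together. Either two of them have the same colour or one of them has $p_c=1$, so every
term tends to zero. For $D_n$, note that $e_r=0$ for $r\geq n-\kappa$ when $\kappa+1$
variables vanish. If $\tQ\geq Q$, the last column has index $n-\kappa-1$ and vanishes by
(\ref{Brr}) and symmetry. If $\tQ<Q$, the last row has index $n-\kappa$. By (\ref{Brr})
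and (\ref{last}) it vanishes even after the last column has been divided by $e_n$.

\medskip\noindent\textbf{Uniqueness:} The proof of the next lemma uses specialization to
strings, the Gordon filtration technique of \cite{FS,FHHSY}.

\begin{lemma}\label{ldeg}
Let $f\neq0$ be a symmetric homogeneous polynomial in $n\geq N$ variables. Suppose that
each monomial omits at most $\kappa$ variables, and that $f=O(\epsilon^2)$ at
(\ref{wheel}). Then there are integers $m'_1,\dots,m'_{N-1}\geq0$ with sum $n$ such that
\begin{equation}
\deg f\geq\sum_cm'_c(m'_c-1)+\sum_{c>\kappa}m'_c\,.\label{deg}
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, $f$ and its gradient vanish whenever $N$ of the variables form a full wheel
$\{\omega^py\}$. For a partition $\lambda$ of $n$ with parts at most $N-1$, let
$f_\lambda(y_1,y_2,\dots)$ be the value of $f$ on the strings
$y_i,\omega y_i,\dots,\omega^{\lambda_i-1}y_i$. Among those $\lambda$ with
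$f_\lambda\neq0$ choose one with maximal $\sum\lambda_i^2$.

Take two strings of lengths $a=\lambda_i\geq b=\lambda_j$ and set $y_j=\omega^ry_i$.
Suppose $r=-v$ or $r=a-b+v$, where $1\leq v\leq\min(b,N-1-a)$. Then the two strings can
be rearranged into strings of lengths $a+v$ and $b-v$, so $f_\lambda$ vanishes by
maximality. If $N-b\leq r\leq a$, the two strings contain a full wheel, and $f_\lambda$
has a double zero. All these values of $r$ are distinct modulo $N$. With multiplicity
their number is $2b$, both for $a+b<N$ and for $a+b\geq N$.

In addition $f_\lambda$ is divisible by $y_i^{\lambda_i-\kappa}$ whenever
$\lambda_i>\kappa$. Thus
\[
\deg f\geq2\sum_{i<j}\min(\lambda_i,\lambda_j)+\sum_i\max(\lambda_i-\kappa,0)\,.
\]
This is (\ref{deg}) with $m'_c=\#\{i:\lambda_i\geq c\}$.
\end{proof}

We now argue by induction on $l$. For $n=Q$ the sum (\ref{P}) is a Hall--Littlewood
symmetrization. It is evaluated by the identity \cite[Chapter III]{Mac}
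\[
\sum_{\text{permutations}}x_1\cdots x_j\prod_{1\leq i<i'\leq Q}
\frac{x_i-tx_{i'}}{x_i-x_{i'}}=[j]_t!\,[Q-j]_t!\;e_j\,,\qquad
[j]_t!=\prod_{i=1}^j\frac{1-t^i}{1-t}\,,
\]
with $t=\omega^{-1}$. Here $j=0$ if $\tQ\geq Q$ and $j=\tQ$ otherwise. The coefficient is
nonzero because $Q<N$. By (\ref{last}), $D_Q$ is also a nonzero multiple of $e_j$.

Let $l\geq1$. The degrees of $P_n$ and $D_n$ agree, since both increase by
$\delta+2N(L-1)$ in the step from $n-N$ to $n$. By the two recursions and the induction
hypothesis there is a constant $\lambda_n\neq0$ such that $f=P_n-\lambda_nD_n$ is
$O(\epsilon^2)$ at (\ref{wheel}). Suppose $f\neq0$. Then
\[
\deg f=\sum_{c=0}^{N-1}\big(m_c(m_c-1)+p_cm_c\big)\,.
\]
Consider the $N$ lists $(p_c,p_c+2,p_c+4,\dots)$. The degree is the sum, over all $c$,
of the first $m_c$ entries of list $c$. This selection takes all entries below $2l$, and
then $Q$ entries equal to $2l$ or $2l+1$. It takes an entry $2l+1$ only if it takes all
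entries $2l$. So $\deg f$ is the sum of the $n$ smallest entries.

The right hand side of (\ref{deg}) is also a sum of $n$ entries, but it leaves one list
unused. It omits an entry which is at most $1<2l$, and is therefore strictly larger than
$\deg f$. This contradicts Lemma \ref{ldeg}. Hence $f=0$. \qed

\section{Proof of Lemma \ref{lgram}}\label{aC}

Let $\bar\varrho=N\varrho/n$. This is a probability density with mean $\bar\theta=0$,
and it is bounded by $C$. The negative part of $V$ is integrable, so
$\langle\bar\varrho,\bar\varrho\rangle\geq-C$. If $L=0$, then $G_\alpha=1$ and $n<N$, and
the claim follows. Assume $L\geq1$.

Andr\'eief's identity, the substitution $\xi_i=e^{-w_i}$ and (\ref{pot}) give
\begin{align*}
G_\alpha&=\frac1{L!}\int\prod_{i<j}(\xi_i^N-\xi_j^N)^2
\prod_i\frac{\xi_i^{2\alpha}\,d\xi_i}{W(\xi_i)^2}\\
&=\frac1{L!}\int d^Lw\,\exp\Big(\sum_{i\neq j}V(w_i-w_j)
-2\sum_i(V*\varrho)(w_i)+\lambda\sum_iw_i\Big)
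\end{align*}
with $\lambda=n-N(L-1)-2\alpha-1$. We place one point in each cell of unit mass. This is a
standard device for lower bounds on logarithmic gases; compare \cite{BG}.

Put $g=L\bar\varrho$. Divide the line into consecutive intervals $J_1,\dots,J_L$ with
$\int_{J_i}g=1$, and let $g_i$ be the restriction of $g$ to $J_i$. Restrict the integral to
the $L!$ permuted copies of $J_1\times\dots\times J_L$. Jensen's inequality for the
probability density $\prod_ig_i(w_i)$ gives
\begin{equation}
\ln G_\alpha\geq\langle g,g\rangle-2\langle g,\varrho\rangle
-\sum_{i=1}^L\Big(\langle g_i,g_i\rangle+\int_{J_i}g\ln g\Big)\,.\label{jensen}
\end{equation}
The term with $\lambda$ has dropped out because $g$ has mean zero. Since $|L-n/N|<1$,
\begin{equation}
\langle g,g\rangle-2\langle g,\varrho\rangle
=-\langle\varrho,\varrho\rangle+(L-n/N)^2\langle\bar\varrho,\bar\varrho\rangle
\geq-\langle\varrho,\varrho\rangle-C\,.\label{main}
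\end{equation}
To estimate the sum in (\ref{jensen}) we split
\[
V(w)=\frac N2|w|+V_0(w)\,,\qquad
V_0(w)=\ln\big(1-e^{-N|w|}\big)\leq\min\big(0,\ln(N|w|)\big)\,.
\]

\noindent\textbf{Short range part:} From (\ref{rho}) we have
$|f_a'/f_a|\leq1/\sin(\pi a/N)\leq N/2$, and hence $|g'/g|\leq N/2$. Let $A_i$ be the
maximum of $g$ on the closure of $J_i$, attained at $w_*$. We claim that
\begin{equation}
\iint V_0(w-w')g_i(w)g_i(w')\,dw\,dw'+\int_{J_i}g\ln g\leq\ln(4N)\,.\label{short}
\end{equation}
The second term is at most $\ln A_i$. For $A_i\leq N$ the claim follows from $V_0\leq0$.
Let $A_i>N$, and suppose that $J_i$ extends a distance $r$ to one side of $w_*$. Since
$g(w)\geq A_ie^{-N|w-w_*|/2}$,
\[
1\geq\frac{2A_i}N\big(1-e^{-Nr/2}\big)\,,
\]
which implies $r\leq2/A_i$. So $J_i$ has length at most $4/A_i$, and the first term of
(\ref{short}) is at most $\ln(4N/A_i)$. This proves (\ref{short}).

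\medskip\noindent\textbf{Long range part:} Let $u(w)=\int_{-\infty}^wg$, and let $\{u\}$ be
its fractional part. Then
\[
\sum_i\iint|w-w'|\,g_i(w)g_i(w')\,dw\,dw'=2\int\{u\}\big(1-\{u\}\big)\,dw\,.
\]
Between $\theta_{\min}=\min\theta_j$ and $\theta_{\max}=\max\theta_j$ the last integrand is
at most $1/4$. We have $f_a(w)\leq Ce^{-|w|}$. To the left of $\theta_{\min}$ the integrand is
therefore at most $u\leq CLe^{w-\theta_{\min}}$. To the right of $\theta_{\max}$ it is at most
$L-u\leq CLe^{\theta_{\max}-w}$. The long range part of $\sum_i\langle g_i,g_i\rangle$ is thus
at most $N\Delta/4+CL$.

Inserting this, (\ref{main}) and (\ref{short}) in (\ref{jensen}), and using $L\leq k$, proves
the lemma. The index $\alpha$ entered only through $\lambda$, so the same bound holds for
$G_\gamma$. \qed

\end{document}
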